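\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{eg}[thm]{Example}
\numberwithin{equation}{section}
\newcommand{\Q}{\mathbb{Q}}\newcommand{\Z}{\mathbb{Z}}\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbf{A}}\newcommand{\T}{\mathbb{T}}\newcommand{\B}{\mathcal{B}}
\newcommand{\cO}{\mathcal{O}}\newcommand{\Qlb}{\overline{\mathbb{Q}}_\ell}
\newcommand{\GL}{\mathrm{GL}}\newcommand{\GO}{\mathrm{GO}}\newcommand{\GSO}{\mathrm{GSO}}
\newcommand{\SO}{\mathrm{SO}}\newcommand{\OO}{\mathrm{O}}\newcommand{\GSp}{\mathrm{GSp}}
\newcommand{\GSpin}{\mathrm{GSpin}}\newcommand{\Spin}{\mathrm{Spin}}
\newcommand{\fr}{\mathrm{fr}}\newcommand{\tG}{\widetilde{G}}\newcommand{\tpi}{\tilde{\pi}}
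\DeclareMathOperator{\Pf}{Pf}\DeclareMathOperator{\Sen}{Sen}\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Res}{Res}\DeclareMathOperator{\rk}{rk}\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}\DeclareMathOperator{\diag}{diag}\DeclareMathOperator{\sn}{sn}

\title{On the orientation of regular polarizable automorphic Galois representations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11F80, 11R39}

\begin{document}
\begin{abstract}
Patrikis showed that a regular algebraic, essentially self-dual cuspidal representation of $\GL_{2n}$ over a totally real field is polarizable, and hence has a compatible system of Galois representations. We prove that this system is compatible as a system valued in the L-group of the general spin group to which the representation descends. No ambiguity from the outer automorphism remains, either in the Frobenius classes or in the Hodge--Tate cocharacters. We also allow the parity of the weights to vary with the infinite place. The system then takes values in the L-group modulo $\pm1$, and it never lifts.
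\end{abstract}
\maketitle

\section{Introduction}
Let $F$ be a totally real field, and let $\Pi$ be a regular algebraic cuspidal representation of $\GL_N(\A_F)$ with $\Pi\cong\Pi^\vee\otimes\omega$. The main theorem of Patrikis \cite[Theorem 2.1]{Pat} says that $\omega_v(-1)$ is the same at all infinite places, so that \cite[Theorem 2.1.1]{BLGGT} attaches a compatible system to $\Pi$. For $N=2n$ the proof descends $\Pi$ to a general spin group. The conjecture of Buzzard and Gee \cite[Conjecture 3.2.2]{BG} predicts that the system matches this descent up to conjugation by the dual group.

When the dual group is $\GSO_{2n}$, this is again a question about signs. A semisimple class in $\GSO_{2n}$ is determined by its characteristic polynomial, its multiplier and its Pfaffian, and $\Pi$ sees only the square of the Pfaffian. One sign is therefore undetermined for each place and each $\ell$. Theorem \ref{main} strengthens the theorem of \cite{Pat} in both conclusion and hypothesis.
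\begin{itemize}
\item We determine these signs, and so prove the Buzzard--Gee conjecture for the descent, for every $F$, every $\omega$ and every regular weight. The symplectic case is \cite[Proposition 4.1]{Pat}, where the orthogonal case is left open.
\item We drop the assumption that $\Pi$ is L-algebraic at all infinite places or C-algebraic at all of them. We obtain a compatible system modulo $\pm1$, again without outer ambiguity, and show that it has no lift to $\GL_{2n}$. This answers the question with which \cite{Pat} ends. Only projective compatibility was obtained there; see also \cite{DLP} for $N=2$.
\end{itemize}

For $\SO_{2n}$, endoscopy gives compatibility up to an outer automorphism at each place \cite{Art,Shin}. The closest earlier work is that of Kret and Shin \cite{KS}. They remove the ambiguity for representations of $\SO_{2n}$ that have a Steinberg component and satisfy a condition on central characters. This covers part of the case of trivial $\omega$ and integral weights, and it is an input to our proof. No twist or totally real base change reduces the case of half-integral weights to a classical form on $\SO_{2n}$. We instead use the trace formula to move the descent to a definite spin group over a larger field, and then twist it into an $\ell$-adic form on $\SO_{2n}$ that need not be classical. Interpolation extends the theorem of Kret and Shin to such forms.

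We use the stabilized twisted trace formula \cite{MW} and, through \cite{KS}, Arthur's classification \cite{Art}. The inputs left pending in those works are supplied in the preprints \cite{AGIKMS,HD}.

We end the introduction with some conventions. Given $\iota\colon\Qlb\xrightarrow{\sim}\C$, we identify the two fields. An embedding $\tau\colon\overline F\to\C$ then determines both an infinite place and a place above $\ell$. Uniformizers correspond to geometric Frobenius elements $\fr_v$, and $c_v\in\Gamma_F$ denotes a complex conjugation. We write $\Sen_\tau(\rho)$ for the Sen operator, normalized to be $1$ for the cyclotomic character, which corresponds to $|\cdot|$. For Hodge--Tate $\rho$ it is the derivative of the Hodge--Tate cocharacter.

An automorphic representation has Satake parameters $t_v$ in the L-group and infinitesimal characters $\mu_\tau$ in the Lie algebra of the dual group. For elements of an algebraic group or of its Lie algebra, $x\sim y$ means that the semisimple parts are conjugate \emph{under the identity component}. As usual, we read the Buzzard--Gee conjecture as a statement about semisimple parts.

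\begin{defn}
Let $w=(w_v)_{v\mid\infty}$ with $w_v\in\{0,1\}$, and write $w_\tau=w_v$ if $\tau$ induces the infinite place $v$. A unitary cuspidal representation of $\GL_N(\A_F)$ is \emph{regular of parity $w$} if, for each $\tau$, the eigenvalues of $\mu_\tau$ are distinct and lie in $w_\tau/2+\Z$.
\end{defn}

Up to twists by powers of $|\cdot|^{1/2}$, constant $w$ gives the regular L- or C-algebraic representations, and non-constant $w$ gives the regular mixed-parity representations of \cite{Pat}.

\section{Removing the outer ambiguity and the parity condition}
For odd $N$ the parity is constant \cite[Lemma 5.1]{Pat} and $\GO_N$ is connected, so neither question arises. Let $\Pi$ be a cuspidal representation of $\GL_{2n}(\A_F)$, regular of parity $w$, with $\Pi\cong\Pi^\vee\otimes\omega$. Then $\omega$ has finite order. By the work of Asgari--Shahidi and Hundley--Sayag (see \cite[Theorem 2.3]{Pat}), $\Pi$ is the transfer of a generic cuspidal representation of a quasi-split group $\tG$, with character $\omega$ on the central $\mathbb G_m$. We put
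\[
(H,\varepsilon)=\begin{cases}(\GSp_{2n},-1)&\text{if }\tG=\GSpin_{2n+1},\\ (\GO_{2n},+1)&\text{if $\tG$ is a form of }\GSpin_{2n}.\end{cases}
\]
The L-group of $\tG$ maps to $H$, and its dual group is $H^0$. The calculations of \cite[\S3]{Pat} treat one place at a time and give
\begin{equation}\label{sign}
\omega_v(-1)=\varepsilon(-1)^{w_v}\qquad(v\mid\infty).
\end{equation}

By a \emph{descent} of $(\Pi,\omega)$ we mean any discrete automorphic representation $\tpi$ of an inner form of $\tG$, with character $\omega$ on $\mathbb G_m$, whose infinitesimal characters $\mu_\tau$ and almost all of whose Satake parameters $t_v\in H(\C)$ are $\GL_{2n}$-conjugate to those of $\Pi$.

\begin{thm}\label{main}
Let $F$ be totally real, and let $\Pi\cong\Pi^\vee\otimes\omega$ be a cuspidal representation of $\GL_{2n}(\A_F)$, regular of any parity $w$. Let $\tpi$ be a descent. There is a finite set of primes $\Sigma$ such that the following hold for every $\ell$ and $\iota$. Call a finite place good if it does not lie above $\Sigma\cup\{\ell\}$.
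\begin{enumerate}
\item There is a continuous $\bar\rho_\iota\colon\Gamma_F\to H(\Qlb)/\{\pm1\}$, unramified at the good places and de Rham above $\ell$, such that
\[
\bar\rho_\iota(\fr_v)\sim t_v\ \text{ for all good }v,\qquad \Sen_\tau(\bar\rho_\iota)\sim\mu_\tau\ \text{ for all }\tau.
\]
\item Suppose $w$ is constant. The representation attached to $\Pi\otimes|\cdot|^{w/2}$ can be realized as $\rho_\iota\colon\Gamma_F\to H(\Qlb)$ in such a way that
\[
\rho_\iota(\fr_v)\sim q_v^{-w/2}t_v\ \text{ for all good }v,\qquad \Sen_\tau(\rho_\iota)\sim\mu_\tau+\tfrac w2\ \text{ for all }\tau.
\]
All the $\rho_\iota(c_v)$ lie in a single $H^0$-conjugacy class, that of the involutions with trace $0$ and multiplier $\varepsilon$.
\item The two lifts of $\bar\rho_\iota(c_v)$ to $H(\Qlb)$ have square $(-1)^{w_v}$. In particular, if $w$ is not constant, then $\bar\rho_\iota$ does not lift to a homomorphism into $\GL_{2n}(\Qlb)$.
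\end{enumerate}
\end{thm}

For the generic descent, part (2) and the known de Rham and crystalline properties of $\rho_\iota$ give \cite[Conjecture 3.2.2]{BG}. We take $\Sigma$ to consist of $2$, the primes below a bound depending only on $n$, and the primes above which $F$, the group, $\tpi$ or $\Pi$ is ramified or the Satake parameters fail to correspond. We make no claim about Pfaffians at those primes, nor about discrete series whose transfer to $\GL_{2n}$ is irregular.

\begin{eg}
Let $n=2$, and let $\Pi$ be the tensor product of two Hilbert modular representations with Hecke polynomials $X^2-a_iX+d_i$ at $v$. The Pfaffian of $t_v$ is $d_2a_1^2-d_1a_2^2$. Its sign records which factor is which, and $\Pi_v$ forgets this. Here the Galois representations of the two factors restore the missing information. For general $n$ there is no such factorization.
\end{eg}

Fix an orientation of the standard quadratic space of dimension $2m$. For an endomorphism $A$ with adjoint $A^*$, let $\Pf(A)$ be the Pfaffian of $A-A^*$. In a hyperbolic basis, its value on $\diag(a_1,\dots,a_m,a_1',\dots,a_m')$ is $\prod(a_i-a_i')$. It is multiplicative in orthogonal sums, and $\Pf(hAh^{-1})=\det(h)\Pf(A)$ for $h\in\OO_{2m}$. In particular it vanishes on $\GO_{2m}\smallsetminus\GSO_{2m}$.

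\begin{lemma}\label{pf}
Two homomorphisms into $\GO_{2m}$ that have the same multiplier and are $\GL_{2m}$-conjugate are $\OO_{2m}$-conjugate. If $x,y\in\GO_{2m}$ have the same multiplier and characteristic polynomial, then $\Pf(x)=\pm\Pf(y)$, and $x\sim y$ if and only if $\Pf(x)=\Pf(y)$. The analogous statement holds in $\mathfrak{so}_{2m}$.
\end{lemma}
\begin{proof}
If $g$ intertwines the homomorphisms, then $g^*g$ commutes with the first. Choose a square root $u$ of $g^*g$ that is a polynomial in $g^*g$. Then $gu^{-1}$ is an orthogonal intertwiner. For the rest we may take $x,y$ semisimple, hence $\OO_{2m}$-conjugate. If $\Pf(x)\ne0$ the claim is clear. If $\Pf(x)=0$, some eigenspace of $x$ is non-degenerate, and a reflection in a vector of that eigenspace commutes with $x$.
\end{proof}

The same argument shows that in $\GSp_{2m}$ and $\mathfrak{sp}_{2m}$ no further invariant is needed. We now recall three results on which the proof rests.

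\begin{thm}[{\cite[Theorem 2.1.1]{BLGGT}}]\label{cm}
Let $k/k^+$ be a CM quadratic extension, and let $\pi$ be a regular L-algebraic cuspidal representation of $\GL_N(\A_k)$. Suppose $\pi^c\cong\pi^\vee\otimes(\chi\circ N_{k/k^+})$ with $\chi_v(-1)$ independent of $v\mid\infty$. Then $\pi$ is essentially tempered, and there is a semisimple representation $r(\pi)$ of $\Gamma_k$ with the following properties. It is unramified and matches the Satake parameter at every $v\nmid\ell$ where $\pi$ is unramified. It is de Rham, with Sen weights given by the infinitesimal character. For a complex conjugation $c$, it carries a non-degenerate symmetric form $B$ with $B(gx,cgc\,y)=r(\chi)(g)B(x,y)$.
\end{thm}

The symmetry of $B$ is the theorem of Bella\"iche and Chenevier \cite{BC}.

\begin{thm}[Kret--Shin]\label{ks}
Let $k$ be totally real and $m\geq3$. Let $E=k$ if $m$ is even, and let $E/k$ be a CM quadratic extension if $m$ is odd. Let $\pi$ be a cohomological cuspidal representation of the quasi-split $\SO_{2m}$ with splitting field $E$. Suppose that each $\mu_\tau$ has distinct eigenvalues, that $-1$ acts trivially on each archimedean component, and that some finite component is a twist of the Steinberg representation. Then there is $\rho\colon\Gamma_k\to\OO_{2m}(\Qlb)$ such that:
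\begin{enumerate}
\item if $p\neq\ell$ is odd and $E$ and $\pi$ are unramified above $p$, then $\rho$ is unramified and $\rho(\fr_v)\sim t_v$ at all $v\mid p$;
\item $\rho$ is de Rham and $\Sen_\tau(\rho)\sim\mu_\tau$;
\item if $v\mid\ell$ and $\pi_v$ has an Iwahori-fixed vector, then $\rho$ is semistable over the compositum of the quadratic extensions of $k_v$.
\end{enumerate}
\end{thm}

This is contained in \cite[Theorems A and B, \S13]{KS}: $\pi$ extends to a representation of $\GSO_{2m}$, to which Theorem A applies. A finite-order twist makes the extension unramified above $p$, or Iwahori-spherical at $v$, without changing the projection of its Galois representation to $\OO_{2m}$.

\begin{thm}[{Cai--Friedberg--Kaplan \cite[Theorem 0.1 and \S2]{CFK}}]\label{cfk}
Every cuspidal representation of the split group $\GSpin_{2m}$ over a number field has a weak transfer to an automorphic representation of $\GL_{2m}$ whose archimedean components are the local Langlands transfers.
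\end{thm}

\section{Construction of the Galois representations}\label{construction}
We first construct a linear representation, leaving its orientation aside. As in \cite[Theorem 4.4]{Pat}, we follow Blasius and Rogawski \cite{BR} in twisting over CM extensions and patching. The next character makes the twists agree exactly.

\begin{lemma}\label{beta}
There is a continuous character $\beta$ of the finite ideles of $F$, with values in a finite extension of $\Q_\ell$, such that
\begin{align*}
\beta(x)&=\textstyle\prod_{\tau\colon F\to\C}\tau(x)^{-w_\tau/2}&&\text{for totally positive $x\in F^\times$ (positive real roots),}\\
\beta(x)&=\textstyle\prod_{\tau\colon F\to\C}\tau(x_\ell)^{-w_\tau/2}&&\text{for $x$ near $1$ ($\ell$-adic binomial series).}
\end{align*}
It can be chosen unramified above any given prime $p\ne\ell$. Two choices differ by a finite-order Hecke character.
\end{lemma}
\begin{proof}
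The second formula defines a character of a compact open subgroup $J_0$ that is maximal away from $\ell$. The two formulas agree on the squares of totally positive units in $J_0$, which have finite index in $\cO_F^\times$. By Chevalley's theorem \cite{Chev} they agree on $F^\times\cap J$ for some open $J\subset J_0$ that is maximal above $p$. They therefore define a character of the finite-index subgroup $F_+^\times J$. Take any extension.
\end{proof}

For a finite extension $k/F$ and a place $v\nmid\ell$ of $k$ below which $\beta$ is unramified, put $b_v=\beta(N_{k/F}\varpi_v)$. The character $\delta(x)=\beta(x)^2\prod\tau(x_\ell)^{w_\tau}$ is trivial on $F_+^\times J$, so it is a finite-order character of $\Gamma_F$. For $x\in F^\times$ we have $\beta(x)^2=\beta(x^2)=\prod|\tau(x)|^{-w_\tau}$. Hence
\begin{equation}\label{delta}
\delta(\fr_v)=b_v^2,\qquad \delta(c_v)=(-1)^{w_v}.
\end{equation}

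Let $k\supset F$ be an imaginary CM field. Say that a Hecke character $\psi$ of $k$ has parity $w$ if its infinite components are $z\mapsto(\tau z/|\tau z|)^{a_\tau}$ with $a_\tau=-a_{\bar\tau}\equiv w_\tau\pmod2$. Such characters exist, and can be chosen unramified above any given prime \cite{Weil,Chev}. The character
\[
\widehat\psi(x)=\psi(x)\,\beta(N_{k/F}x)\prod_{\tau\colon k\to\C}\tau(x_\ell)^{(a_\tau+w_\tau)/2}
\]
of the finite ideles is trivial on $k^\times$, because $z^{(a+w)/2}\bar z^{(w-a)/2}=(z/|z|)^a|z|^w$. It is thus a character of $\Gamma_k$, with $\widehat\psi(\fr_v)=b_v\psi(\varpi_v)$ and $\Sen_\tau(\widehat\psi)=a_\tau/2$. Its square is locally algebraic.

\begin{prop}\label{tilde}
There is a semisimple $\tilde\rho\colon\Gamma_F\to H(\Qlb)$ with multiplier $\omega\delta$ and the following properties. At each good $v$ where $\beta$ is unramified, $\tilde\rho$ is unramified and $\tilde\rho(\fr_v)$ has the characteristic polynomial of $b_vt_v$. The operator $\Sen_\tau(\tilde\rho)$ has the characteristic polynomial of $\mu_\tau$, and $\tilde\rho\otimes\tilde\rho$ is de Rham. Moreover the eigenvalues of $t_v$ have absolute value $1$ for $v$ not above $\Sigma$.
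\end{prop}
\begin{proof}
Let $k/F$ be a CM quadratic extension such that the base change $\Pi_k$ is cuspidal; this excludes finitely many $k$. Choose $\psi$ of parity $w$. Then $\Pi_k\otimes\psi^{-1}$ is regular L-algebraic. By \eqref{sign} it satisfies the hypothesis of Theorem \ref{cm}, with $\chi=\omega\psi^{-1}|_{\A_F^\times}$. This gives the last assertion. Put
\[
\rho_k=r(\Pi_k\otimes\psi^{-1})\otimes\widehat\psi.
\]
Its Frobenius eigenvalues are $b_v$ times the Satake parameters of $\Pi_k$. By the Chebotarev theorem, the $\rho_k$ are Galois-invariant and agree over composita. The patching lemma \cite[Lemma 1]{Sor} gives a semisimple $\tilde\rho\colon\Gamma_F\to\GL_{2n}(\Qlb)$ restricting to all of them. The assertions above $\ell$ can be checked over any $k$. For the assertion at $v$, take $v$ split in $k$ and $\psi$ unramified above $v$.

It remains to find the pairing. Let $\eta_k$ be the quadratic character of $k/F$, and choose $k$ so that $\omega\delta\eta_k$ does not occur in $\tilde\rho\otimes\tilde\rho$. With $B$ as in Theorem \ref{cm}, the form $B'(x,y)=B(x,cy)$ is $\Gamma_k$-equivariant with multiplier $\omega\delta$. By the choice of $k$ it is $\Gamma_F$-equivariant with that multiplier. Thus
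\[
B'(y,x)=B(cx,y)=B'(cx,cy)=\omega\delta(c)B'(x,y),
\]
and $\omega\delta(c)=\varepsilon$ by \eqref{sign} and \eqref{delta}.
\end{proof}

\section{$\ell$-adic forms on definite orthogonal groups}\label{definite}
Let $k$, $E$ and $m\ge3$ be as in Theorem \ref{ks}. Assume that $k$ has at least two places above $\ell$ and that they all split in $E$. Let $G=\SO(V)$ be a totally definite inner form of the group in that theorem, quasi-split at all finite places. Let $L/\Q_\ell$ be a large finite extension, with integers $\cO$ and residue field $\mathbb F$. Let $\Sigma'$ be a finite set of primes containing $2$, $\ell$ and those ramified in $E$, and let $K^\ell$ be a tame level that is hyperspecial outside $\Sigma'$. Put
\[
\B=C\Bigl(G(k)\backslash G(\A_k^\infty)/K^\ell\textstyle\prod_{v\mid\ell}\{\pm1\},\,L\Bigr).
\]
This space of continuous functions is a representation of the product of the groups $\overline G_v=G(k_v)/\{\pm1\}$, $v\mid\ell$. Each $\overline G_v$ is open in $G^{\rm ad}(k_v)$.

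\begin{thm}\label{ladic}
Let $\phi\in\B$ be a Hecke eigenvector outside $\Sigma'$, with Satake parameters $t_v$. Suppose that $\phi$ is locally analytic and has an infinitesimal character $(\mu_\tau)$, where each $\mu_\tau$ has distinct eigenvalues. Then there is a semisimple $\rho\colon\Gamma_k\to\OO_{2m}(\Qlb)$, unramified outside $\Sigma'$, with $\rho(\fr_v)\sim t_v$ for all $v$ not above $\Sigma'$ and $\Sen_\tau(\rho)\sim\mu_\tau$ for all $\tau$.
\end{thm}

A \emph{weight} will be an irreducible algebraic representation $\xi=\bigotimes_{v\mid\ell}\xi_v$ of $\Res_{k/\Q}G^{\rm ad}$. We call it \emph{regular} if its infinitesimal characters have distinct eigenvalues. This means that the last coordinate of the highest weight is non-zero at every embedding. For $K\subset\prod\overline G_v$ compact open, $\Hom_K(\xi,\B)\otimes\Qlb$ is the sum of the spaces $(\pi^\infty)^{KK^\ell}$ over the automorphic $\pi$ with $\pi_\infty=\xi$.

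\subsection{Steinberg points}
We need the Zariski density of points with a Steinberg component; compare \cite{EP,FS} for supercuspidal points. We get it by counting multiplicities of large algebraic representations. The next lemma is in the spirit of Harris's estimate in the level aspect \cite{Har}, and of Fu's estimate in the weight aspect for products of $\mathrm{SL}_2$ \cite{Fu}.

For a compact $\ell$-adic Lie group $K$, put $\Lambda_K=\cO[[K]][1/\ell]$. For a finitely generated $\Lambda_K$-module $N$, let $\rk_KN$ be the rank of $N$ over the domain $\Lambda_{K_0}$ divided by $[K:K_0]$, where $K_0$ is any uniform open subgroup.

\begin{lemma}\label{asymp}
Let $K$ be compact open in the $\Q_\ell$-points of an adjoint semisimple group. There are non-zero algebraic representations $W_1,W_2,\dots$ such that, for any non-zero algebraic representations $U_j$ and any finitely generated $\Lambda_K$-module $N$,
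\[
\lim_{j\to\infty}\frac{\dim(N\otimes W_j\otimes U_j)_K}{\dim(W_j\otimes U_j)}=\rk_KN.
\]
\end{lemma}
\begin{proof}
Take $K_0$ normal, of dimension $d$, and let $R_j=\mathbb F[K_0/K_0^{\ell^j}]$. Polynomials are dense in $C(K_0,L)$. So some algebraic representation $Y_j$ has a $K_0$-stable lattice whose reduction contains $R_j$. Since $K_0$ is pro-$\ell$, the tensor product of $R_j$ with any finite-dimensional representation over $\mathbb F$ is a successive extension of copies of $R_j$. Take $W_j=Y_j^{\otimes r}$ with $(1-\dim R_j/\dim Y_j)^r<1/j$. A reduction of $W_j\otimes U_j$ then has a filtration in which copies of $R_j$ account for a proportion at least $1-1/j$ of the dimension.

Let $a\in\cO[[K_0]]$ have non-zero reduction. The graded ring of $\mathbb F[[K_0]]$ is $\mathbb F[x_1,\dots,x_d]$, and that of $R_j$ is its quotient by the $x_i^{\ell^j}$. Let $\prod x_i^{e_i}$ be the leading monomial of the symbol of $a$. For large $j$, the rank of $a$ on $R_j$ is at least $\prod(\ell^j-e_i)$. Hence its cokernel on $W_j\otimes U_j$ has dimension $o(\dim W_j\otimes U_j)$. This proves the lemma for the modules $\Lambda_K/\Lambda_Ka$ with $0\neq a\in\Lambda_{K_0}$. By right exactness it follows for all modules of rank zero.

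A finite normal subgroup of $K$ acts trivially on the Lie algebra, so it is trivial. By \cite[Theorem A]{AB}, $\mathbb F[[K]]$ is a prime ring, and hence so is $\Lambda_K$. Its Ore localization $Q$ at $\Lambda_{K_0}\smallsetminus\{0\}$ is therefore simple Artinian. Thus $Q\otimes N^{u}\cong Q^{u'}$ for some integers $u>0$ and $u'\geq 0$, and $u'/u=\rk_KN$. Clearing denominators on the left and on the right gives maps $\Lambda_K^{u'}\to N^u$ and $N^u\to\Lambda_K^{u'}$ with cokernels of rank zero. These give the upper and lower bounds.
\end{proof}

Let $I_v\subset\overline G_v$ be the image of an Iwahori subgroup. Fix a set $P$ of places above $\ell$, a place $v_0\in P$, and regular $\xi_v$ for the places $v\mid\ell$ outside $P$. Put
\[
\B_P=\Hom_{\prod_{v\notin P}I_v}\Bigl(\bigotimes_{v\notin P}\xi_v,\ \B\Bigr).
\]
Let $\T_P$ be the completed Hecke algebra over $\cO$, generated by the operators outside $\Sigma'$, that acts faithfully on $\B_P$. It is compact and semi-local. A \emph{Steinberg point} of $\T_P$ is the eigensystem of an automorphic representation that contributes to $\B_P$, has regular weight, and is a twist of the Steinberg representation at $v_0$.

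\begin{prop}\label{dense}
An element of $\T_P$ that vanishes at all Steinberg points is zero.
\end{prop}
\begin{proof}
Let $0\ne T\in\T_P$. For every compact open $K\subset\prod_{v\in P}\overline G_v$, the space $\B_P$ is a direct summand of some $C(K,L)^r$, because $G$ is definite. So its dual $M$ is finitely generated projective over $\Lambda_K$. The submodule $TM$ is non-zero and torsion-free. Hence $\rk_K(TM)=\kappa/\vol(K)$, with $\kappa>0$ independent of $K$. Also $\Hom_K(W,\B_P)$ is dual to $(M\otimes W)_K$ for algebraic $W$.

Let $\mathcal P_\sigma$ be the parahoric subgroups of $\Spin(V)(k_{v_0})$ attached to the faces $\sigma$ of an alcove. Let $K_\sigma$ be the product of the image of $\mathcal P_\sigma$ in $\overline G_{v_0}$ with the $I_v$ for $v\in P\smallsetminus\{v_0\}$. Every $\mathcal P_\sigma$ contains the centre, so the volumes of the $K_\sigma$ are proportional to those of the $\mathcal P_\sigma$.

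Tensor together the sequences of Lemma \ref{asymp} for the finitely many $K_\sigma$. Then tensor the $j$th term with an irreducible representation whose highest weight has very large last coordinates. We get representations $W_j'$ whose constituents are all regular. The lemma, applied to $M$ and $M/TM$, gives
\[
\lim_j\frac1{\dim W_j'}\sum_\sigma(-1)^{\dim\sigma}\dim\bigl(T\cdot\Hom_{K_\sigma}(W_j',\B_P)\bigr)=\kappa\sum_\sigma\frac{(-1)^{\dim\sigma}}{\vol(K_\sigma)}.
\]
The right side is non-zero, because Serre's Euler--Poincar\'e measure is non-zero. So some $\pi$ of regular weight has $T(\pi)\neq0$ and $\sum(-1)^{\dim\sigma}\dim\pi_{v_0}^{\mathcal P_\sigma}\ne0$.

By Casselman's theorem, this sum vanishes for every irreducible unitary representation of $\Spin(V)(k_{v_0})$ other than the trivial and Steinberg representations; for both facts see \cite[\S\S1--2]{Kot}. If the trivial representation occurred in $\pi_{v_0}$, strong approximation would make $\pi_\infty$ trivial, and the trivial weight is not regular. So $\pi_{v_0}$ is a twist of the Steinberg representation.
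\end{proof}

Each Steinberg point $x$ has a representation $\rho_x$ as in Theorem \ref{ks}. Indeed, the Euler--Poincar\'e function at $v_0$, twisted by a character, has zero transfer to the proper endoscopic groups. The trace formulas of $G$ and of its quasi-split form therefore agree on test functions with this component. Linear independence of characters gives a cuspidal representation of the quasi-split form that is cohomological of the same weight, is a twist of Steinberg at $v_0$, and is unchanged at the other finite places. See \cite[\S6]{KSp}.

\subsection{Proof of Theorem \ref{ladic}}
Let $\T$ be the algebra $\T_P$ for the set $P$ of all places above $\ell$. By Proposition \ref{dense} and compactness, $\T$ is a closed subring of $\prod_x\Qlb$, where $x$ runs over the Steinberg points. Let $f$ be $\Pf$ or a coefficient of the characteristic polynomial. The continuous map $g\mapsto(f(\rho_x(g)))_x$ sends Frobenius elements into $\T$. So it is a map $f_\T\colon\Gamma_k\to\T$. Let $f_\phi$ be its specialization at $\phi$; then $f_\phi(\fr_v)=f(t_v)$. The pseudocharacter $\tr_\phi$ is the trace of a semisimple $\rho\colon\Gamma_k\to\GL_{2m}(\Qlb)$, unramified outside $\Sigma'$.

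The $\OO_{2m}$-invariant functions on $\OO_{2m}^r$ are generated by traces of words \cite{Pro}. Hence the map $\OO_{2m}^r/\!/\OO_{2m}\to\GL_{2m}^r/\!/\GL_{2m}$ is a closed immersion. Choose $g_1,\dots,g_r$ whose images generate $\rho(\Gamma_k)$ topologically. The equations of this closed subvariety hold for every tuple $(\rho_x(g_i))_i$. They therefore hold over $\T[1/\ell]$, and so for $(\rho(g_i))_i$. After conjugation, $\rho$ thus takes values in $\OO_{2m}$.

Similarly, $\Pf(A)\Pf(A')$ is an $\OO_{2m}$-invariant of the pair $(A,A')$, so it is a polynomial in traces. We obtain
\[
\Pf_\phi(g)\Pf_\phi(g')=\Pf(\rho(g))\Pf(\rho(g'))\qquad(g,g'\in\Gamma_k).
\]
Hence $\Pf_\phi=\pm\Pf\circ\rho$ with a single sign. Conjugating by a reflection if necessary, we make the sign $+$. By Lemma \ref{pf}, $\rho(\fr_v)\sim t_v$.

We turn to the Sen operators. Fix $\tau$, inducing $v\mid\ell$, and an algebraic representation $\lambda$ of $\SO_{2m}$. As above, the characteristic polynomials of the $\lambda\circ\rho_x|_{\Gamma_E}$ define a continuous determinant over $\T$ in the sense of \cite{Che}. It specializes at $\phi$ to that of $\lambda\circ\rho$, as one sees on Frobenius elements. Its restriction to $\Gamma_{k_v}$ gives a map $R\to\T$, where $R$ is a finite product of local pseudodeformation rings.

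Let $y$ be an eigensystem in $\Hom_{I}(\xi,\B)$, where $I=\prod_{v'\mid\ell}I_{v'}$ and $\xi$ is regular. We claim that the Sen weights at $y$ and $\tau$ are the eigenvalues of $\lambda(\mu_\tau(\xi))$. Take $P=\{v_0\}$ with $v_0\ne v$, and use the weights of $\xi$ outside $P$. Then $y$ is a point of $\T_P$. By Theorem \ref{ks}, all Steinberg points of $\T_P$ have the predicted Hodge--Tate weights at $v$ and are semistable over one fixed extension of $k_v$. These two conditions define a Zariski closed subset of $\operatorname{Spec}R[1/\ell]$, by \cite{WE}. Proposition \ref{dense} shows that $y$ lies in it, which proves the claim.

We pass from these points to $\phi$ by the method of Dospinescu, Pa\v sk\=unas and Schraen \cite{DPS}. Each coefficient $a$ of the Sen polynomial at $\tau$ is a rigid function on the generic fibre of $R$ \cite{PQ}. Since $\B$ is admissible, such functions act continuously on its locally analytic vectors $\B^{\rm la}$ \cite[\S3.1]{BHS}. Let $z$ be the element of the centre of the enveloping algebra whose value on $(\mu_{\tau'})$ is the corresponding coefficient for $\lambda(\mu_\tau)$. Let $z'$ be the one with value $\prod\Pf(\mu_{\tau'})$, with one factor for each embedding of $k$.

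The operator $z'(a-z)$ kills all $I$-algebraic vectors: $z'$ kills those of irregular weight, and the claim deals with the others. These vectors are dense in $\B^{\rm la}$, because $\B$ is a summand of some $C(I,L)^r$ and polynomials are dense in the locally analytic functions on $I$. So $z'(a-z)\phi=0$. Since $z'$ acts on $\phi$ by a non-zero scalar, $\lambda(\Sen_\tau\rho)$ and $\lambda(\mu_\tau)$ have the same characteristic polynomial. This holds for all $\lambda$, so $\Sen_\tau(\rho)\sim\mu_\tau$. \qed

\section{Proof of Theorem \ref{main}}
Until \S\ref{end} we assume $H=\GO_{2n}$. Fix a prime $p\notin\Sigma\cup\{\ell\}$, and take $\beta$ unramified above $p$. Let $U$ be the set of places $v\mid p$ of $F$ at which the Satake parameter of $\tpi$ has non-zero Pfaffian. Call a finite extension of $F$ \emph{admissible} if it is unramified above $p$ and the places of $U$ split completely in it. Composita of admissible fields are admissible. All groups and representations below are unramified above $p$.

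\subsection{Systems of parameters}
A \emph{system} $t$ of rank $m$ over an admissible field $k$ consists of semisimple $\SO_{2m}$-conjugacy classes $t_v\in\GO_{2m}(\C)$ for $v\notin S$, and $\mu_\tau\in\mathfrak{so}_{2m}(\C)$ for $\tau\colon\overline F\to\C$. Here $S$ is a finite set of places. We enlarge it freely, but it never contains a place above $p$. Systems have orthogonal sums $t\boxplus t'$ and base changes $t_{k'}$. We call $t$ \emph{pure} if:
\begin{enumerate}
\item[(i)] the eigenvalues of each $t_v$ have absolute value $1$;
\item[(ii)] the eigenvalues of each $\mu_\tau$ are distinct and lie in $w_\tau/2+\Z$;
\item[(iii)] $\Pf(t_v)\ne0$ for $v$ above $U$.
\end{enumerate}
We call $t$ \emph{Galois} if there are an admissible $k'\supset k$ and a semisimple $\rho\colon\Gamma_{k'}\to\GO_{2m}(\Qlb)$, unramified outside $S$, with $\rho(\fr_v)\sim b_v(t_{k'})_v$ outside $S$ and $\Sen_\tau(\rho)\sim\mu_\tau$ for all $\tau$.

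Each property holds for $t$ if and only if it holds for an admissible base change of $t$. Summands of pure systems are pure, and sums of Galois systems are Galois. The system of $\tpi$ is pure by Proposition \ref{tilde}.

\begin{lemma}\label{real}
Let $G$ be a quasi-split $\GSpin_{2m}$ over a totally real admissible field, with quadratic character $\eta$. Let $\pi$ be a unitary automorphic representation with pure system and with character $\omega_\pi$ on $\mathbb G_m$. For $v\mid\infty$ we have $\eta_v(-1)=(-1)^m$ and $\omega_{\pi,v}(-1)=(-1)^{w_v}$. Moreover $\pi_v$ does not occur in a representation unitarily induced from a proper Levi subgroup.
\end{lemma}
\begin{proof}
The contragredient and the complex conjugate of $\pi_v$ are isomorphic. Their infinitesimal characters have Pfaffians $(-1)^m\Pf(\mu_\tau)$ and $\eta_v(-1)\Pf(\mu_\tau)$, and $\Pf(\mu_\tau)\neq0$. This gives the first formula. The second is clear for $m=1$. For $m\geq2$, a unitary representation of the real spin group with the infinitesimal character of a finite-dimensional representation is cohomological \cite{SR}, so the two have the same central character. Finally, a real infinitesimal character of a unitary representation of $\GL_r(\mathbb R)$ is stable under negation. A factor $\GL_r$ in the inducing data would therefore give $\mu_\tau$ a repeated eigenvalue.
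\end{proof}

\begin{lemma}\label{tempered}
Let $G$ be the split $\GSpin_{2m}$ over an admissible field. Let $\pi$ occur in a representation unitarily induced from a discrete automorphic representation of a Levi subgroup, possibly $G$ itself. If the system of $\pi$ is pure, then the inducing representation is cuspidal and $\pi_\infty$ is tempered.
\end{lemma}
\begin{proof}
Taking determinants of blocks of $t_v$ in (i) shows that the cuspidal support of $\pi$ is unitary. So the inducing representation is a unitary cuspidal $\sigma_1\otimes\dots\otimes\sigma_r\otimes\pi_0$, with the $\sigma_i$ on general linear groups and $\pi_0$ on a split general spin group. For the same reason, the transfer of $\pi_0$ in Theorem \ref{cfk} has unitary cuspidal support, so it is irreducibly induced, unitary and generic. The standard bound for unitary generic representations of general linear groups now gives $|a+b|<1$ for every character $z^a\bar z^b$ in the archimedean parameters of the inducing data. By (ii), $a+b\in\Z$. Hence $a+b=0$.
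\end{proof}

\subsection{The trace formula}
Let $G$ be a quasi-split $\GSpin_{2m}$, $m\ge2$, over a totally real admissible $k$. Let $X$ be either an inner form of $G$, in which case we put $k'=k$, or the twisted space $\Res_{k'/k}G\rtimes\theta$ of an admissible quadratic extension $k'/k$.

For a system $t$ over $k'$, let $I^X_t$ be the $t$-part of the discrete part of the trace formula. It is a combination of (twisted) characters of constituents of representations unitarily induced from discrete automorphic representations of Levi subgroups. If $k'=k$ and $t$ is pure, the infinitesimal character is regular, so $I^X_t$ is just the trace on the $t$-part of the discrete spectrum. For test functions that are units outside $S$, the stabilization \cite[X.8]{MW} reads
\begin{equation}\label{stab}
I^X_t(\varphi)=\sum_{G'}i(X,G')\sum_{t'\mapsto t}S^{G'}_{t'}(\varphi^{G'}).
\end{equation}
Here $G'$ runs over the elliptic endoscopic data unramified outside $S$, the constants $i(X,G')$ are positive, and the $S^{G'}_{t'}$ are stable. The set $S$ must contain the places of small residue characteristic, which is why we put the small primes in $\Sigma$.

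One datum is $G$ itself, and for it $t'\mapsto t$ means $t'_{k'}=t$. Each of the others can be represented by a product $G_a\times G_b$ of smaller quasi-split even general spin groups, and $(t_a,t_b)\mapsto t$ means $(t_a)_{k'}\boxplus(t_b)_{k'}=t$.

To see this, note that the centre of $G^\vee$ is $\C^\times$ with trivial Galois action. We may therefore assume that the extension of $W_k$ in the datum commutes exactly with its semisimple element. By ellipticity we may take that element to be $s=\diag(1_{2a},-1_{2b})$, or $\tilde s=(s,1)\rtimes\hat\theta$ in the twisted case. The untwisted case is now clear. In the twisted case the extension consists of elements $(x,x)\tilde s^{\,e}$, where $x\in{}^LG$ commutes with $s$ and $e\in\{0,1\}$ is its image in $\mathrm{Gal}(k'/k)$. Sending such an element to $x\cdot\diag(1_{2a},\sqrt{-1}\cdot1_{2b})^e$ embeds the extension in ${}^L(G_a\times G_b)$. This gives auxiliary data, and over $W_{k'}$ the resulting transfer is the orthogonal sum.

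Applying \eqref{stab} recursively, we obtain the following. If $t$ is pure and $S^G_t\ne0$, then $t$ is a sum of systems of discrete automorphic representations of quasi-split even general spin groups over $k$. The same holds if $I^X_t\neq0$ for an inner form $X$.

\begin{prop}\label{key}
Let $k$ be totally real and admissible, and let $\pi$ be a discrete automorphic representation of a quasi-split $G=\GSpin_{2m}$ over $k$. If the system $t$ of $\pi$ is pure, then it is Galois.
\end{prop}
\begin{proof}
Let $E$ be the splitting field of $G$. It is admissible by (iii). By Lemma \ref{real} it is totally real for even $m$ and imaginary CM for odd $m$. We use induction on $m$. If $m=1$, then $\pi$ is a Hecke character $\psi$ of $E$ of parity $w$, and we take $\rho=\diag(\widehat\psi,\widehat{\psi^c})$ on $\Gamma_E$.

Let $m\geq2$, and suppose that $t$ is not Galois. Call a system \emph{related} to $t$ if the two have a common admissible base change. Such a system is pure and not Galois. By induction and the preceding paragraph, all terms with $G'\ne G$ vanish in \eqref{stab} for a related system. In particular $S^G_{t'}=I^G_{t'}$ for related $t'$ over $k$.

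\emph{Step 1: base change.} We use positivity, as in \cite{Lab}. Let $k'/k$ be admissible and quadratic, with twisted space $X$. Choose a compact open $K=\prod K_v$, hyperspecial outside $S$, with $\pi^K\neq0$. Take $K_v$ very small at the places of $S$ that do not split in $k'$. Its elements are then squares, hence norms, and $1_K$ is the transfer of a function $\varphi^\infty$ \cite[\S\S3.1, 3.3]{Lab}. Put
\[
\Theta(f_\infty)=\sum_{t'_{k'}=t_{k'}}I^G_{t'}(f_\infty1_K).
\]
This is stable, and it is a non-empty finite sum of irreducible unitary characters. As a function it therefore does not vanish identically on any neighbourhood of $1$. By \eqref{stab} and the Weyl integration formula,
\begin{equation}\label{norm}
\varphi_\infty\mapsto I^X_{t_{k'}}(\varphi_\infty\varphi^\infty)\quad\text{is a non-zero multiple of the function}\quad x\mapsto\Theta(\mathcal Nx),
\end{equation}
where $\mathcal N$ is the norm. Elements near $1$ are norms, so this distribution is non-zero. If $k'$ is totally real, Lemma \ref{real} excludes the proper Levi subgroups. Then $t_{k'}$ is the system of a discrete representation of $G(\A_{k'})$, and we may replace $k$ by $k'$.

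\emph{Step 2: reductions.} We can prescribe the completions of such a $k'$ at finitely many finite places not above $p$. Repeating Step 1, we arrange the following.
\begin{enumerate}
\item[(a)] $E=k$ if $m$ is even.
\item[(b)] $[k:\Q]$ is even, $k$ has at least two places above $\ell$, and they all split completely in $E(\sqrt{-1})$.
\item[(c)] $\omega_\pi\delta=\chi^2$ for a finite-order character $\chi$ of $\Gamma_k$, unramified above $p$.
\end{enumerate}
For (c), note that $\omega_\pi\delta$ is totally even, by Lemma \ref{real} and \eqref{delta}. The obstruction to a square root lies in $\mathrm{Br}(k)[2]$ and is supported at the finite places where $\omega_\pi\delta$ ramifies. A quadratic extension that is non-split at those places kills it. A quadratic twist then makes $\chi$ unramified above $p$.

Let $Z$ be the centre of the derived group of $G$. For $v\mid\ell$, the group $Z(k_v)$ has order $4$ by (b), and it maps onto $\{\pm1\}\subset\SO_{2m}$. Let $\xi=\bigotimes_{v\mid\ell}\xi_v$ be the algebraic representation of $\Res_{k/\Q}G$ with infinitesimal characters $\mu_\tau+w_\tau/2$. We also arrange:
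\begin{enumerate}
\item[(d)] for $v\mid\ell$, $Z(k_v)$ acts trivially on $\pi_v$ and on $\xi_v$.
\end{enumerate}
Indeed, take $k'$ non-split at all $v\mid\ell$, and let $\zeta_v$ be the character of $Z(k_v)$ on $\pi_v$. Translating $\varphi_v$ by $z\in Z(k_v)$ translates its transfer by $z^2$. So in Step 1 we may replace $1_{K_v}$ by $\sum_z\zeta_v(z)^{-2}1_{z^2K_v}$. This function has non-negative trace on every irreducible representation and positive trace on $\pi_v$. The resulting representation over $k'$ has character $\zeta_v^2$ on $Z(k_v)$. The character on $\xi_v$ is squared as well. Doing this twice gives (d).

\emph{Step 3: the case $m=2$.} Now $G=\{(g_1,g_2)\in\GL_2^2:\det g_1=\det g_2\}$, and $\pi$ is cuspidal by Lemma \ref{tempered}. It occurs in the restriction of a cuspidal $\pi_1\otimes\pi_2$ \cite[\S3.1]{Var}, and $t$ is the tensor product of their parameters. After twisting $\pi_1$ and $\pi_2$ by mutually inverse characters, both are unramified above $p$ and have central characters of finite order. They are regular, with parities whose sum is $w$ modulo $2$. Choose an admissible CM quadratic extension $k'$ over which both remain cuspidal. Choose characters $\psi_i$ of $k'$ with these parities, unramified above $p$. Then
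\[
r(\pi_{1,k'}\otimes\psi_1^{-1})\otimes r(\pi_{2,k'}\otimes\psi_2^{-1})\otimes\widehat{\psi_1\psi_2}
\]
shows that $t$ is Galois, a contradiction. From now on $m\geq3$.

\emph{Step 4: ellipticity.} Choose $K$ with $\pi^K\neq0$ and $K_v\supset Z(k_v)$ for $v\mid\ell$. We claim that, for some $t'$ over $k$ with $t'_E=t_E$, the character $f_\infty\mapsto I^G_{t'}(f_\infty1_K)$ is not identically zero on the regular elliptic set of $G(k_\infty)$.

If $m$ is even, take $t'=t$. By Lemma \ref{tempered}, every archimedean component that occurs is tempered. By the last assertion of Lemma \ref{real}, it is in the discrete series. The characters of these representations are linearly independent on the elliptic set, which proves the claim.

If $m$ is odd, apply \eqref{norm} with $k'=E$. Our condition on $K$ is allowed, since the places above $\ell$ split in $E$. By Lemma \ref{tempered}, the representations occurring in $I^X_{t_E}$ are tempered at infinity. They therefore all have the same archimedean component, with parameter $z\mapsto(z/\bar z)^{\mu_\tau}$. This is the base change of the discrete series packet of $G(k_\infty)$ with infinitesimal character $\mu$. By Clozel's character identity \cite{Clo}, its twisted character is $\pm\Theta_\mu\circ\mathcal N$, where $\Theta_\mu$ is the stable character of that packet. Thus $\Theta$ is a non-zero multiple of $\Theta_\mu$ on the set of norms. An elliptic maximal torus of $G(k_\infty)$ is connected, so its elements are squares, hence norms. So $\Theta$ is not identically zero on the elliptic set, and the same holds for one of its summands.

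In the odd case the multiplier of $t'$ is $\omega_\pi$ or $\omega_\pi\eta$, and Lemma \ref{real} excludes the second.

\emph{Step 5: passage to an $\ell$-adic orthogonal form.} The group $G$ is attached to a quadratic space that has signature $(m,m)$ at every real place if $m$ is even, and $(m+1,m-1)$ if $m$ is odd. As $[k:\Q]$ is even, there is a totally positive definite space $V$ isometric to it at all finite places. Apply \eqref{stab} to $X=\GSpin(V)$ and $t'$. Only $G$ contributes. At infinity, the transfer of a stable character to $X$ is, up to sign, its restriction to the elliptic set. By Step 4, $X$ has an automorphic representation $\pi'$ with system $t'$ and a $K$-fixed vector.

Let $\sn\colon X\to\mathbb G_m$ be the spinor norm. It is $z\mapsto z^2$ on the central $\mathbb G_m$, and it is totally positive on $X(k)$. Since $X(k_\infty)$ is connected, $\pi'_\infty=\xi\otimes\prod_\tau(\tau\circ\sn)^{-w_\tau/2}$. A $K$-fixed vector gives an $X(k_\infty)$-equivariant map $j$ from $\pi'_\infty$ to the automorphic forms. For $0\ne y\in\xi$ and $g\in X(\A_k^\infty)$, put
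\[
\phi(g)=\chi(\sn g)^{-1}\,\beta(N_{k/F}\sn g)\cdot j(\xi(g_\ell)y)(g).
\]
Left translation by $\gamma\in X(k)$ multiplies the last factor by $\prod\tau(\sn\gamma)^{w_\tau/2}$. By Lemma \ref{beta}, $\phi$ is left $X(k)$-invariant. The central $\mathbb G_m$ acts on it by $\chi^{-2}\delta\omega_\pi=1$. So $\phi$ is a non-zero continuous function on $\SO(V)(k)\backslash\SO(V)(\A_k^\infty)$.

By (d), $\phi$ lies in the space $\B$ of \S\ref{definite}, for a set $\Sigma'$ not containing $p$. It is locally analytic with infinitesimal character $(\mu_\tau)$, and it is an eigenvector with Satake parameters $\chi(\fr_v)^{-1}b_vt'_v$. Let $\rho$ be given by Theorem \ref{ladic}. Then $\chi\otimes\rho$ shows that $t'$ is Galois. Since $t'$ is related to $t$, this is a contradiction.
\end{proof}

\subsection{Conclusion}\label{end}
We claim that $\tilde\rho$ in Proposition \ref{tilde} can be chosen so that
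\begin{equation}\label{match}
\tilde\rho(\fr_v)\sim b_vt_v,\qquad\Sen_\tau(\tilde\rho)\sim\mu_\tau
\end{equation}
for all $\tau$ and all good $v$ at which $\beta$ is unramified. For $H=\GSp_{2n}$ this is automatic.

For $H=\GO_{2n}$, fix one embedding $\tau_0$, and conjugate $\tilde\rho$ by an element of $\OO_{2n}$ so that $\Sen_{\tau_0}(\tilde\rho)\sim\mu_{\tau_0}$. This normalization does not involve $p$. For each $p$ as above, the system of $\tpi$ is a sum of systems to which Proposition \ref{key} applies. It is therefore Galois, with some admissible $k'$ and some $\rho'$. By the Chebotarev theorem and Lemma \ref{pf}, $\rho'$ and $\tilde\rho|_{\Gamma_{k'}}$ are conjugate by an element of $\OO_{2n}$. Their Sen operators at $\tau_0$ have the same non-zero Pfaffian, so that element lies in $\SO_{2n}$. This proves \eqref{match} for all $\tau$, and for the places of $U$, since they split in $k'$. At the other places above $p$ the Pfaffians vanish, and Lemma \ref{pf} applies directly.

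Now define $\bar\rho_\iota=\delta^{-1/2}\tilde\rho$ modulo $\pm1$. Multiplying $\beta$ by a finite-order character multiplies $\tilde\rho$ by that character and $\delta$ by its square. So $\bar\rho_\iota$ does not depend on $\beta$, and at each good place we may take $\beta$ unramified. The tensor square is a faithful representation of $H/\{\pm1\}$, so $\bar\rho_\iota$ is de Rham. Part (1) now follows from \eqref{match} and \eqref{delta}. The lifts $\pm\delta(c_v)^{-1/2}\tilde\rho(c_v)$ have square $(-1)^{w_v}$, which is part (3).

If $w$ is constant, then $\chi_0=\beta|\cdot|^{-w/2}$ is trivial on $F_+^\times$. It is a character of $\Gamma_F$ with $\chi_0(\fr_v)=b_vq_v^{w/2}$ and Sen weights $-w/2$. Put $\rho_\iota=\chi_0^{-1}\otimes\tilde\rho$. This too is independent of $\beta$, and \eqref{match} gives the two relations in (2). Finally, $\rho_\iota(c_v)$ has multiplier $\varepsilon$ by \eqref{sign}, and trace zero by the theorem of Caraiani and Le Hung \cite{CLH}. In the orthogonal case its Pfaffian is zero. So in both cases these invariants determine its $H^0$-conjugacy class. \qed

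\begin{rmk}
Self-duality enters the patching in Proposition \ref{tilde} only through Theorem \ref{cm}. Using \cite{HLTT} instead, the same argument attaches to every regular mixed-parity cuspidal representation of $\GL_{2n}(\A_F)$ a system valued in $\GL_{2n}/\{\pm1\}$. It matches the Satake parameters at almost all places and has no lift to $\GL_{2n}$.
\end{rmk}

\end{document}
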